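\documentclass[letterpaper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[margin=1in]{geometry}
\renewcommand{\qedsymbol}{$\blacksquare$}
\newcommand{\dia}{$\diamond$}
\newtheorem{thm}{Theorem}[section]
\newtheorem{nota}[thm]{Notation}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\ip}[1]{\langle #1\rangle}

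\begin{document}
\title[A Limit Law for the Real Condition Number]{A Universal Limit Law for the Condition Number of Random Real Polynomial Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the asymptotic distribution of Cucker's condition number for a random system of $n-1$ real forms of fixed degree $d\ge2$ in $n$ variables, as $n\to\infty$. The coefficients in the Weyl basis are i.i.d.\ and sub-Gaussian, with mean $0$ and variance $1$. They may be discrete. The distance to the real discriminant, multiplied by $\frac2{\sqrt\pi}(n-1)\sqrt{d-1}\,d^{(n-2)/2}$, converges to a standard exponential variable, and this approximation keeps its relative accuracy down to exponentially small probabilities. These are nonlinear counterparts of the theorems of Edelman, Tao--Vu, and Sah--Sahasrabudhe--Sawhney on the least singular value.
\end{abstract}
\maketitle

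\section{Introduction}
The number of real roots of a polynomial system changes only when the system crosses the real discriminant. A numerical method that counts real roots must therefore resolve the distance from its input to the discriminant, and the reciprocal of that distance controls both cost and working precision \cite{cucker,M1,cond}. How large is this reciprocal for a random input? Does the answer depend on the distribution of the coefficients?

For linear systems both questions have been answered. Edelman \cite{Ed} found the limit law of the least singular value of a Gaussian matrix, and Tao and Vu \cite{TV} proved that this law is universal. Rudelson and Vershynin \cite{RV1} showed that the least singular value of an i.i.d.\ sub-Gaussian $n\times n$ matrix is below $\eps/\sqrt n$ with probability at most $C\eps+e^{-cn}$. Sah, Sahasrabudhe, and Sawhney \cite{SSS} replaced $C$ by $1+o(1)$, and for random signs the constant $1$ predicted by Spielman and Teng has recently been obtained \cite{HC,Gong}. We answer both questions for nonlinear systems of fixed degree.

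\begin{dfn}
Let $m:=n-1$ and let $P=(p_1,\dots,p_m)$, where
\[p_i(x)=\sum_{|\alpha|=d}c_{i,\alpha}\binom d\alpha^{1/2}x^\alpha\in\R[x_1,\dots,x_n].\]
The system has $N:=m\binom{n+d-1}d$ coefficients, and its {\em Weyl--Bombieri norm} is $\|P\|_W:=(\sum c_{i,\alpha}^2)^{1/2}$. Set
\[L(P):=\min_{x,v\in S^{n-1},\ x\perp v}\sqrt{|P(x)|^2+\tfrac1d|DP(x)v|^2}.\]
The {\em real condition number} is $\tilde\kappa(P):=\|P\|_W/L(P)$, with $\tilde\kappa(P):=\infty$ if $L(P)=0$. \dia
\end{dfn}

\noindent By \cite[Prop.\ 3.1]{M2}, $L(P)$ is the Weyl--Bombieri distance from $P$ to the set $\Sigma_\R$ of systems with a multiple real root.

\subsection{From Tail Bounds to Exact Asymptotics}
The basic Gaussian estimate is due to Cucker, Krick, Malajovich, and Wschebor. For equal degrees it reads as follows.

\begin{thm}\label{CKMW}\cite[Thm.\ 1.2]{M3}
Let $n\ge3$, $d\ge2$, and $M':=1+8d^2\sqrt{m^5Nd^m}$. If the $c_{i,\alpha}$ are independent standard Gaussians, then $\Prob(\tilde\kappa(P)\ge tM')\le\sqrt{1+\log(tM')}/t$ for $t\ge1$.
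\end{thm}

Erg\"ur, Paouris, and Rojas \cite{EPR1} removed the need for orthogonal invariance. Under sub-Gaussian and small ball hypotheses they obtained a tail of roughly $t^{-1/2}$, at a scale of order $\sqrt{nN}\,(Cd^2\log(ed))^{2n-3}$ with $C$ depending on the distribution. They pointed out that the true rate of decay was unknown even for Gaussians, and that for square systems their upper bounds on $\tilde\kappa/\sqrt N$ are exponential in $n$ while their lower bounds are not. Later estimates \cite{EPR2,CET} treat structured systems and other norms, again for continuous distributions. The extension to discrete distributions is raised in \cite{EPR2}. For a closely related model that does include random signs, the main theorem of Nguyen \cite{Ng} gives a bound of the shape $\Prob(L(P)\le\delta)\le C^n\sqrt\delta+e^{-cn}$.

We work with the following model.

\begin{nota}\label{model}
Fix $d\ge2$ and a real random variable $\xi$ with $\E\xi=0$, $\E\xi^2=1$, and $\Prob(|\xi|\ge t)\le2e^{-t^2/K^2}$ for some $K$ and all $t>0$. The $c_{i,\alpha}$ are independent copies of $\xi$. We set
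\[\Lambda:=\frac2{\sqrt\pi}\,(n-1)\sqrt{d-1}\;d^{(n-2)/2}.\qquad\text{\dia}\]
\end{nota}

\begin{thm}\label{main}
There are a constant $c>0$, depending only on $\xi$, and a sequence $o_n\to0$, depending only on $d$ and $\xi$, such that for all large $n$ and all $\eps\ge0$,
\[\Big|\Prob\big(\mathrm{Dist}(P,\Sigma_\R)\le\eps/\Lambda\big)-(1-e^{-\eps})\Big|\le o_n\min\{\eps,1\}+e^{-cn}.\]
\end{thm}

\begin{cor}\label{maincor}
Uniformly in $t>0$,
\[\Prob\big(\tilde\kappa(P)\ge t\Lambda\sqrt N\big)=(1+o(1))\big(1-e^{-1/t}\big)+O(e^{-cn}).\]
In particular, $\tilde\kappa(P)/(\Lambda\sqrt N)$ converges in distribution to the Fr\'echet law $e^{-1/t}$.
\end{cor}

To our knowledge the limit law is new even for Gaussian coefficients. It shows that the tail is $1/t$, with no logarithmic factor, over an exponentially long range of $t$. It also shows that $\tilde\kappa/\sqrt N$ really is exponentially large: its order is $n$ times the square root of the B\'ezout number. For fixed $d$, the scale in Theorem \ref{CKMW} is too large by a factor of order $n^{3/2}$. Finally, the distribution of $\xi$ does not affect even the leading constant.

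The proof counts the very small local minima of the function defining $L(P)$, by an integral of Kac--Rice type, and shows that their number is asymptotically Poisson. The closest models for this plan are the theorems of Yakir and Zeitouni \cite{YZ} and Cook and Nguyen \cite{CN} on the minimum modulus of a trigonometric polynomial. Here the dimension grows, so the integrand is a product over $n-1$ equations times a large determinant. A constant loss per equation would change the answer exponentially.

Several ingredients have earlier sources. Converting one nearly singular point into a set of positive volume is the method of \cite{Ng,EPR1}. We replace the cylinders used there by ellipsoids adapted to the Jacobian. Our treatment of arithmetic obstructions adapts the least common denominator method of \cite{RV1,RV2}, which Nguyen \cite{Ng} first applied to polynomial systems. Lemma \ref{gram} extends to planes an inequality used by Subag \cite{Su} for pairs of roots. The universality of the leading constant comes from Theorem \ref{universal}, which evaluates a conditioned product of absolute determinants up to a factor $1+o(1)$ and may be useful for other Kac--Rice computations.

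\section{Technical Background}\label{sec:back}
Throughout, $n$ is large. We fix an integer $r_0\ge8$ and a number $\eps_0\ge1$. The constants $c,C>0$ may change from line to line. They may depend on $d,\xi,r_0,\eps_0$ and on other quantities declared to be fixed, and all $O(\cdot)$ and $o(\cdot)$ terms are uniform in everything else. We use the scales
\[e^{-n}\le\eps\le\eps_0,\qquad\delta:=\eps/\Lambda,\qquad R:=n^{0.55}\delta,\qquad\lambda:=\exp(-n^{0.55}).\]
Thus $\delta\le e^{-n/3}$. Both $\delta$ and $e^{-cn^{0.6}}$ are smaller than every fixed power of $\lambda$, while $\lambda e^{C\sqrt n\log n}\to0$.

We write $|\cdot|$ for the Euclidean norm of a vector or tensor, $\|\cdot\|$ for the operator norm, and $\pi_V$ for the orthogonal projection onto $V$. The symmetrized tensor product of vectors is written $y_1\cdots y_d$, and $E^{(d)}$ is the space of symmetric tensors in $E^{\otimes d}$. A symmetric tensor has orthonormal coordinates $T_\alpha=\binom d\alpha^{1/2}T_{i_1\dots i_d}$, where $x^\alpha=x_{i_1}\cdots x_{i_d}$. We put $\ip{p_i,T}:=\sum_\alpha c_{i,\alpha}T_\alpha$ and $P(T):=(\ip{p_i,T})_{i\le m}$, so that $P(x^d)$ is the value of $P$ at $x$. Let $\|P\|_\op$ be the maximum of $|P(y_1\cdots y_d)|$ over unit vectors $y_1,\dots,y_d$. Expanding in an orthonormal basis of $E$ gives
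\begin{equation}\label{lowdim}
|P(T)|\le(\dim E)^{d/2}\|P\|_\op|T|\qquad(T\in E^{(d)}).
\end{equation}

Let $\cM\subset\R^{2n}$ be the manifold of orthonormal pairs $z=(x,v)$, and let $\Pi(z)$ be the span of $x$ and $v$. It has dimension $2m-1$ and volume
\begin{equation}\label{volM}
\mathrm{Vol}(\cM)=\sqrt2\,\mathrm{Vol}(S^{n-1})\mathrm{Vol}(S^{n-2})=2\sqrt2\,(2\pi)^m/(m-1)!.
\end{equation}
Integrals over $\cM^k$ are taken with respect to volume, unless we indicate the normalized measure $\mu$. Define
\[G(z):=\big(P(x^d),\,P(\sqrt d\,x^{d-1}v)\big)\in\R^{2m}.\]
Then $L(P)=\min_\cM|G|$. Let $\sigma(z)$ be the least singular value of $DG(z)$ on the tangent space of $\cM$.

Let $A(z)$ be the $m\times(n-2)$ matrix of $w\mapsto P(\sqrt d\,x^{d-1}w)$ in an orthonormal basis of $\Pi(z)^\perp$. Let $b(z):=P(\binom d2^{1/2}x^{d-2}v^2)$ and $B(z):=[A\,|\,b]$. The $n+1$ tensors used to define $G$, $A$, and $b$ are orthonormal. Put
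\[J:=d^{(n-2)/2}\sqrt{d-1}\,|\det B|\sqrt{\det A^\top A},\qquad\bar J:=d^{n/2}\det(\Id+BB^\top),\]
and $J_t:=\det(DG^\top DG+t^2\Id)^{1/2}$. Clearly $J\le\bar J$.

{\em For the rest of this section we assume $\|P\|_\op\le n^2$.} Viewing $z$ as an $n\times2$ matrix, we use the chart $\zeta\mapsto(z+\zeta)(\Id+\zeta^\top\zeta)^{-1/2}$, defined for small tangent vectors $\zeta$. Its derivative is within $C|\zeta|$ of an isometry, and in this chart the first two derivatives of $G$ are $O(n^2)$.

\begin{lem}\label{jac}
Suppose $|G(z)|\le\lambda^2$. Then at $z$:
\begin{enumerate}
\item $J\le2J_\lambda$, and $J=(1+o(1))J_0$ if $\sigma\ge\lambda/2$.
\item $J_\lambda\le C\bar J$, and $J_\lambda\le Cn^4\lambda\bar J$ if $\sigma\le3\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
Use the orthonormal tangent vectors $(w,0)$, $(v,-x)/\sqrt2$, $(0,w)$, where $w$ runs through the basis of $\Pi(z)^\perp$. Differentiation and Euler's identity give
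\[DG(z)=\begin{pmatrix}\sqrt d\,A&0\\ *&B'\end{pmatrix}+O(|G(z)|),\qquad B':=[\sqrt{d-1}\,b\,|\,A],\qquad\|*\|\le Cn^2.\]
Since $B'$ is square, the product of the singular values of the block matrix is $J$. They differ from those of $DG$ by $O(\lambda^2)$, which proves (1).

Let $t:=n^{-4}$. Form $\mathsf M$ from $DG$ by multiplying the last $m$ rows by $t$ and dividing the last $m$ columns by $t$. A minor of $DG$ that omits $l$ columns is at most $t^{-l}$ times the corresponding minor of $\mathsf M$, in absolute value. By Cauchy--Binet, $J_t^2\le\det(\mathsf M^\top\mathsf M+\Id)$. Since $\mathsf M$ is within $O(n^{-2})$ of $\mathrm{diag}(\sqrt dA,B')$, we get $J_t\le C\bar J$. Finally $J_\lambda\le J_t$, and if $\sigma\le3\lambda$ the least singular value contributes a further factor $C\lambda/t$.
\end{proof}

\begin{dfn}
A {\em fold} is a critical point $z$ of $|G|^2$ on $\cM$ with $|G(z)|\le R$ and $\sigma(z)\ge\lambda$. Folds come in {\em orbits} $\{(\pm x,\pm v)\}$ of four, on which $|G|$ is constant. We let $\mathsf N$ be the number of orbits. \dia
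\end{dfn}

\begin{lem}\label{folds}
\begin{enumerate}
\item If $|G(w)|\le R$ and $\sigma(w)\ge2\lambda$, then there is a fold within distance $\lambda^4$ of $w$.
\item Distinct folds are at least $\lambda^3/2$ apart. Folds $(x,v)$ and $(x',v')$ in distinct orbits satisfy $|x\pm x'|\ge\lambda^5$. Also $\mathsf N\le e^{C_dn}$, where $C_d$ depends only on $d$.
\item Fix $u>0$ and let $\phi_u$ be the density of $N(0,u^2\delta^2\Id)$ on $\R^{2m}$. For a fold $z$,
\[\int_{|w-z|\le\lambda^4,\ |G(w)|\le2R}\phi_u(G(w))J(w)\,dw=\frac{1+o(1)}{\sqrt{2\pi}\,u\delta}\exp\Big(-\frac{|G(z)|^2}{2u^2\delta^2}\Big).\]
\end{enumerate}
\end{lem}

\begin{proof}
Center the chart at a point with $|G|\le R$ and $\sigma\ge\lambda$. On the ball $|\zeta|\le\lambda^3$ we have $|G(\zeta)-G(0)|\ge\lambda|\zeta|/2$, and half the Hessian of $|G|^2$ is $DG^\top DG+O(n^4\lambda^3)$, which is positive definite. So $|G|^2$ has a unique critical point in this ball, and it is a minimum with $|\zeta|\le4R/\lambda$. This gives (1) and the first claim of (2).

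Suppose $|x-x'|<\lambda^5$. Then $|DP(x)v'|\le Cn^2\lambda^5$. Since $DG(z)(0,w)=(0,Aw)$, the least singular value of $A(z)$ is at least $\lambda$. Hence the component of $v'$ orthogonal to $\Pi(z)$ is $O(n^2\lambda^4)$, and $(x',v')$ is within $O(n^2\lambda^4)$ of one of $(x,\pm v)$. The orbits therefore coincide. Replacing $x'$ by $-x'$ handles the other sign.

With their Lagrange multipliers, the folds are isolated points of a real algebraic set in $\R^{2n+3}$ defined in degree at most $2d$. Such a set has at most $2d(4d-1)^{2n+2}$ components \cite{Mi}. This completes (2).

On the domain in (3) we have $|\zeta|\le6R/\lambda$. As $z$ is critical,
\[|G(\zeta)|^2=|G(z)|^2+|DG(z)\zeta|^2+o(\delta^2),\]
and $J=(1+o(1))J_0(z)$ by Lemma \ref{jac}. The domain contains $\{|DG(z)\zeta|\le R/2\}$, and $R/(\delta\sqrt n)\to\infty$. A Gaussian integral in $2m-1$ variables gives (3).
\end{proof}

We will need several points at once. For $\bz=(z_1,\dots,z_k)\in\cM^k$ with $r:=2k\le r_0$, put $E(\bz):=\sum_j\Pi(z_j)$ and
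\[T_\bz(t):=\sum_j\big(t_{2j-1}x_j^d+t_{2j}\sqrt d\,x_j^{d-1}v_j\big)\in E(\bz)^{(d)}\qquad(t\in\R^r).\]
Define the matrix $\Gamma(\bz)$ and the vectors $X_i(\bz)\in\R^r$ by
\[t^\top\Gamma t=|T_\bz(t)|^2,\qquad\ip{t,X_i}=\ip{p_i,T_\bz(t)}.\]
Then $\Gamma\preceq k\,\Id$, and $(X_i)_{i\le m}$ is a rearrangement of $(G(z_j))_{j\le k}$. For a positive definite $r\times r$ matrix $\Theta$, let $\phi_\Theta$ be the density of $N(0,\Theta)$.

\begin{lem}\label{volume}
Let $\lambda^C\le\tau\le1$, $\eta:=n^2\delta/\tau$, and
\[F(\bw):=\prod_{i\le m}\phi_{\eta^2\Gamma(\bw)}(X_i(\bw))\prod_{j\le k}\bar J(w_j).\]
Suppose $\Gamma(\bz)\succeq\tau^2\Id$ and $|G(z_j)|\le R$ for all $j$. Then there is a set $U$, within distance $\lambda^4$ of $\bz$, on which $\Gamma\succeq\frac12\tau^2\Id$ and $\sum_iX_i^\top\Gamma^{-1}X_i\le Cn\eta^2$, such that $\int_UF\ge c\eta^{-k}$. If $k=1$ and $\sigma(z_1)\le\lambda$, then $\int_UF\ge c/(n^4\lambda\eta)$.
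\end{lem}

\begin{proof}
Let $\mathsf L$ be the derivative of $(X_i)_{i\le m}$ at $\bz$, let $q:=k(2m-1)$, and let $\Gamma=\Gamma(\bz)$. Put
\[Q:=\mathsf L^\top(\Id_m\otimes\Gamma^{-1})\mathsf L+k^{-1}\lambda^2\Id.\]
This is the pullback of $(\Id_m\otimes\Gamma^{-1})\oplus k^{-1}\Id$ under $\zeta\mapsto(\mathsf L\zeta,\lambda\zeta)$. The $q$ largest eigenvalues of that direct sum have product at most $k^k(\det\Gamma)^{-m}$. By interlacing,
\[\det Q\le k^k(\det\Gamma)^{-m}\prod_jJ_\lambda(z_j)^2.\]
Let $U:=\{\zeta^\top Q\zeta\le2q\eta^2\}$. On $U$ we have $|\zeta|\le C\sqrt n\,\eta/\lambda$. So $\Gamma(\bw)$ and $J_\lambda(w_j)$ are within factors $1+O(n^{-2})$ of their values at $\bz$. In the norm defined by $\Id_m\otimes\Gamma^{-1}$, the vector $(X_i(\bw))_i$ differs from $\mathsf L\zeta$ by at most $C(R+n^2|\zeta|^2)/\tau\le C\eta/n$. This gives the stated properties of $U$ and, by Lemma \ref{jac}(2),
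\[F\ge c\,(2\pi\eta^2)^{-km}(\det\Gamma)^{-m/2}e^{-\zeta^\top Q\zeta/2\eta^2}\prod_jJ_\lambda(z_j)\quad\text{on }U.\]
At least half of the Gaussian integral lies in $U$, so $\int_UF\ge c\eta^{q-2km}=c\eta^{-k}$. The last claim uses the second bound in Lemma \ref{jac}(2).
\end{proof}

The next lemma is where $d\ge2$ makes distinct folds decorrelate.

\begin{lem}\label{gram}
Let $z\in\cM$, let $V\subset\R^n$ be a subspace, and let $a\ge a'$ be the eigenvalues of the compression of $\pi_V$ to $\Pi(z)$. Let $\Gamma_V$ be the Gram matrix of $x^d$ and $\sqrt d\,x^{d-1}v$ modulo $V^{(d)}$. Then
\[\det\Gamma_V\ge(1-a^d)(1-a^{d-1}a')\ge(1+a)(1-a)(1-a'),\qquad\Gamma_V\succeq c\,\dist(x,V)^4\,\Id.\]
\end{lem}

\begin{proof}
The compression of $\pi_V^{\otimes d}$ to $\Pi(z)^{(d)}$ has eigenvalues $a^{d-l}a'^l$ for $0\le l\le d$. The matrix $\Id-\Gamma_V$ is a further compression to a plane, so interlacing gives the first claim.

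For the second, let $f\perp V$ be a unit vector with $\ip{f,x}=\theta:=\dist(x,V)$. Contraction with $f$ has norm at most $1$ and kills $V^{(d)}$. It sends $t_1x^d+t_2\sqrt d\,x^{d-1}v$ to
\[\big(t_1\theta+t_2\ip{f,v}/\sqrt d\big)x^{d-1}+t_2\theta\,\tfrac{d-1}{\sqrt d}\,x^{d-2}v.\]
The two terms are orthogonal, so the norm is at least $\max\{\theta|t_1|-|t_2|,\,c\theta|t_2|\}\ge c\theta^2|t|$.
\end{proof}

\section{Condition Number of Random Polynomial Systems}
\subsection{Introducing Randomness}
From now on $P$ is as in Notation \ref{model}, and $p$ denotes one of its equations, with coefficients $c_\alpha$. We start with three standard facts.

First, a union bound over nets on $d+1$ spheres gives
\begin{equation}\label{norm}
\Prob(\|P\|_\op>t\sqrt n)\le e^{-ct^2n}\qquad(t\ge C).
\end{equation}
Second, let $\beta$ have independent, uniformly sub-Gaussian coordinates of mean $0$ and variance $1$, and let $\pi$ be an orthogonal projection of rank $s$. The Hanson--Wright inequality \cite{RV3} gives, for fixed $l$,
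\begin{equation}\label{HW}
\big\||\pi\beta|^2-s\big\|_{L^l}\le C\sqrt s.
\end{equation}
Third, let $u$ be uniform on the unit sphere of a space of dimension $n'\le n$, and let $V$ be a subspace of dimension $\nu<n'$. Since $\dist(u,V)^2$ has a Beta distribution,
\begin{equation}\label{beta}
\E\,\dist(u,V)^{-(n'-\nu-1)}\le3n^{\nu/2}.
\end{equation}

Let $\varphi(s):=\E e^{is\xi}$. Since $|\varphi(s)|^2\le1-s^2+Cs^4$, we have $|\varphi(s)|\le\exp(-s^2/2+Cs^4)$. Put
\[\Psi(T):=\sum_\alpha\big(1-|\varphi(T_\alpha)|^2\big).\]
The following lemma lets us insert polynomial weights into Fourier integrals.

\begin{lem}\label{weight}
Let $h$ be a polynomial of degree at most $q$ in the coefficients of $p$, and possibly in further independent variables. Then
\[|\E\,e^{i\ip{p,T}}h|\le2^{q/2}\|h\|_{L^2}\,e^{-\Psi(T)/4}.\]
\end{lem}

\begin{proof}
Write $\varphi_\alpha:=\varphi(T_\alpha)$ and expand $\prod_\alpha\big(\varphi_\alpha+(e^{ic_\alpha T_\alpha}-\varphi_\alpha)\big)$. The terms are mutually orthogonal, and those with more than $q$ centered factors are orthogonal to $h$. The others have total squared norm at most
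\[2^q\prod_\alpha\big(|\varphi_\alpha|^2+\tfrac12(1-|\varphi_\alpha|^2)\big)\le2^qe^{-\Psi(T)/2}.\qedhere\]
\end{proof}

\subsection{Small Ball Estimates Without a Density}
We must estimate probabilities at the exponentially small scale $\delta$. For discrete $\xi$ this requires arithmetic information about the points involved. The constant $\gamma\in(0,\frac1{10})$ below will be chosen in Theorem \ref{structure}.

\begin{dfn}
A subspace $E\subset\R^n$ is {\em spread} if $\dist(y,\R^I)\ge\gamma|y|$ for all $y\in E$ and all $I\subset\{1,\dots,n\}$ with $|I|\le n^{3/4}$. It is {\em $H$-regular} if, in addition,
\[\dist(y,\Z^n)\ge n^{1/3}\quad\text{for all }y\in E\text{ with }\rho_0\le|y|\le H,\qquad\rho_0:=n^{3/8}/4.\qquad\text{\dia}\]
\end{dfn}

\noindent A vector with $|y|\le\rho_0$ has at most $n^{3/4}/4$ coordinates exceeding $1/2$ in absolute value. So a spread subspace is $\rho_0$-regular.

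\begin{lem}\label{fourier}
Let $E$ be $H$-regular with $\rho_0\le H\le(ed)^n$, let $W\subset E^{(d)}$ have dimension at most $r_0$, and let $\eta\ge c_1n^{1/4}/H$ with $c_1>0$ fixed. For $0\le\tau\le\sqrt n$,
\[\int_{T\in W,\ |T|\ge\tau}e^{-\eta^2|T|^2/2-\Psi(T)/4}\,dT\le Ce^{-c\tau^2}.\]
\end{lem}

\begin{proof}
For $T\in E^{\otimes l}$ and a set $I$ with $|I|\le d-l$, let $F_l(T,I)$ be the sum of $\dist(T_{i_1\dots i_l},\Z)^2$ over all tuples of distinct indices outside $I$. We claim that
\[F_l(T,I)\ge c\min\{|T|^2,\ n^{2/3+3(l-1)/4}\},\]
provided $|T|\le H$ when $l=1$, and $|T|\le n^{3/8}H/2$ when $l\ge2$.

For $l=1$ this follows from spreadness if $|T|\le\rho_0$, and from regularity otherwise. For $l\ge2$, let $T_i\in E^{\otimes(l-1)}$ be the slices in the first index. Discard those with $i\in I$ and those with $|T_i|>2n^{-3/8}|T|$. Fewer than $n^{3/4}$ are discarded. By spreadness, applied to each fiber, the others have total squared norm at least $\gamma^2|T|^2$. Summing over them, we have for any $M>0$
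\[\sum\min\{|T_i|^2,M\}\ge\gamma^2\min\{|T|^2,Mn^{3/4}/4\}.\]
Each has norm at most $H$, and $F_l(T,I)\ge\sum F_{l-1}(T_i,I\cup\{i\})$. The claim follows by induction.

Let $\bar\xi$ be the difference of two independent copies of $\xi$. Then $\Prob(1\le|\bar\xi|\le C)\ge c$ and
\[1-|\varphi(s)|^2=\E(1-\cos s\bar\xi)\ge8\,\E\,\dist(s\bar\xi/2\pi,\Z)^2.\]
Keeping only the square-free monomials and applying the claim to $\sqrt{d!}\,\bar\xi T/2\pi$, we get
\[\Psi(T)\ge c\min\{|T|^2,n^{5/4}\}\qquad\text{for }|T|\le cn^{3/8}H.\]
Beyond this range, $\eta|T|\ge cn^{5/8}$. So the part of the integral with $|T|\ge n^{5/8}$ is at most $e^{Cn-cn^{5/4}}$, and the rest is bounded by a Gaussian tail.
\end{proof}

\begin{lem}\label{lattice}
Let $\rho_0\le\rho\le(ed)^n$ and $r\le r_0$. The probability that a uniformly random $r$-dimensional subspace contains a vector $y$ with $\rho\le|y|\le2\rho$ and $\dist(y,\Z^n)\le3n^{1/3}$ is at most $n^{-n/25}$.
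\end{lem}

\begin{proof}
Write the subspace as the range of a Haar distributed isometry $Y:\R^r\to\R^n$. Take an $n^{1/3}$-net of $\{\rho\le|a|\le2\rho\}\subset\R^r$ with at most $(C\rho)^r$ points. The ball of radius $3\rho$ in $\R^n$ contains at most $(C(1+\rho/\sqrt n))^n$ lattice points. By \eqref{beta} with $\nu=1$, the vector $Ya$ is within $4n^{1/3}$ of a given one with probability at most $3\sqrt n\,(4n^{1/3}/\rho)^{n-2}$. The total is at most
\[C^n\rho^{r+2}\big(n^{1/3}/\rho+n^{-1/6}\big)^n\le C^nn^{-n/24}.\qedhere\]
\end{proof}

For $\dim E\le r_0$, let $I(E):=\{i:|\pi_Ee_i|>n^{-1/4}\}$, so that $|I(E)|\le r_0\sqrt n$. Split each $T\in E^{(d)}$ as $T'+T''$, where $T'$ retains the monomials whose variables all lie in $I(E)$. Since $|T_{i_1\dots i_d}|\le|T|\prod_l|\pi_Ee_{i_l}|$,
\begin{equation}\label{split}
\max_\alpha|T''_\alpha|\le Cn^{-1/4}|T|,\qquad\text{and}\qquad|T''|\ge\gamma|T|\ \text{ if $E$ is spread.}
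\end{equation}

Consider the unit tensors that lie in $V^{(d)}$ for some $V\subset\R^I$ with $\dim V\le r_0$ and $|I|\le r_0\sqrt n$. This set has a $\frac1n$-net $\cT$, contained in it, of size $e^{C\sqrt n\log n}$. Fourth moments give a $\tau_0>0$, depending only on $\xi$, with $\E\cos(\tau_0\ip{p,T})\le1-\tau_0^2/4$ for all unit $T$. Let $\cS_0$ be the event that
\[\frac1m\sum_i\cos(\tau_0\ip{p_i,T})\le1-\tau_0^2/8\qquad\text{for all }T\in\cT.\]
On $\cS_0$ we have $|P(T)|\ge\sqrt m/2$ for all $T\in\cT$. By Hoeffding's inequality, $\Prob(\cS_0^c)\le e^{-c_*n}$, where $c_*\in(0,1)$ depends only on $\xi$.

Let $\cS$ be the following event: for all subspaces $E\subset\R^n$ and $W\subset E^{(d)}$ with $1\le\dim E=\dim W\le r_0$, and all $H\in[n,(ed)^n]$,
\[\|P|_W\|\le n^{5/6}/H\quad\Longrightarrow\quad E\text{ is $H$-regular.}\]

\begin{thm}\label{structure}
Let $K_0:=C_dr_0+2$. If $\gamma$ is a sufficiently small constant, then $\Prob(\cS_0\setminus\cS)\le e^{-K_0n}$.
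\end{thm}

\begin{proof}
By \eqref{norm} we may assume $\|P\|_\op\le C\sqrt n$, at a cost $e^{-2K_0n}$. Fix the common dimension $r$. We use the following covering principle twice.

Let $0<\eta<1$, and consider a deterministic class of pairs $(E,W)$ such that:
\begin{enumerate}
\item[(a)] $\int_We^{-\eta^2|T|^2/2}|\E e^{i\ip{p,T}}|\,dT\le C_1$ for every pair in the class;
\item[(b)] the isometries $\R^r\to\R^n$ lying within $\eta$ of an isometry whose range is some $E$ from the class have Haar measure at most $\beta$.
\end{enumerate}
Then the probability that $\|P|_W\|\le\eta\sqrt n$ for some pair in the class is at most $(CC_1)^n\eta^{-C}\beta$, with $C$ independent of $\gamma$.

To see this, describe a pair by an isometry onto $E$ and an orthonormal $r$-frame in $(\R^r)^{(d)}$. By comparing volumes, a maximal $\eta$-separated subset of the class has at most $\beta(C/\eta)^{rn+C}$ elements. By \eqref{lowdim}, the event forces $\|P|_W\|\le C\eta\sqrt n$ at one of them. For a fixed $W$, Fourier inversion and (a) give $\E\exp(-|\pi_Wp|^2/2\eta^2)\le C_1\eta^r$. By Markov's inequality and independence, $\|P|_W\|\le C\eta\sqrt n$ has probability at most $e^{Cn}(C_1\eta^r)^m$. The principle follows.

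{\em Subspaces that are not spread.} Suppose $\cS_0$ holds and $\|P|_W\|\le n^{-1/6}$. For $T\in W$, the definition of $\cS_0$ and \eqref{lowdim} give $|P(T')|\ge\sqrt n|T'|/3$ and $|P(T'')|\le C\sqrt n|T''|$. Hence $|T''|\ge c|T|$ on $W$, with $c$ independent of $\gamma$.

Take the class of pairs with this last property and with $E$ not spread, and take $\eta=\gamma$. By the first part of \eqref{split}, $|\E e^{i\ip{p,T}}|\le e^{-|T''|^2/4}$ for $|T|\le cn^{1/4}$. The remaining part of the integral in (a) is $o(1)$. So (a) holds with $C_1$ independent of $\gamma$. A $\gamma$-net of $S^{r-1}$, a union bound over $I$, and \eqref{beta} give
\[\beta\le e^{o(n)}(3\gamma)^{n-n^{3/4}-1}\le\gamma^{n/2}.\]
For small $\gamma$ the resulting probability is at most $e^{-2K_0n}$. We now fix such a $\gamma$.

{\em Spread subspaces that are not $H$-regular.} Such an $E$ is $\rho$-regular but not $2\rho$-regular for some $\rho=2^j\rho_0<H$. Take this as the class, with $\eta=n^{1/3}/\rho$. Then $n^{5/6}/H\le\eta\sqrt n$. Lemmas \ref{weight} and \ref{fourier} give (a), and Lemma \ref{lattice} gives (b) with $\beta=n^{-n/25}$. The probability is at most $C^nn^{-n/25}$ for each of the $O(n)$ values of $\rho$.
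\end{proof}

We put $\cE:=\cS\cap\{\|P\|_\op\le n^2\}$. Thus $\Prob(\cE^c)\le3e^{-c_*n}$.

\subsection{Rough Bounds for the Number of Folds}
We now count tuples of folds, with a loss that is subexponential in $n$. Write $X$ for the vector $X_i(\bz)$ of the single equation $p$, and define $\Gamma''(\bz)$ by $t^\top\Gamma''t=|T_\bz(t)''|^2$. If $E(\bz)$ is spread, then $\gamma^2\Gamma\preceq\Gamma''\preceq\Gamma$.

\begin{lem}\label{rough}
Let $E(\bz)$ be $H$-regular with $n\le H\le(ed)^n$. Suppose $\Gamma$ is invertible and $\Theta\succeq c(n^{1/4}/H)^2\Gamma$.
\begin{enumerate}
\item $|\E\,\phi_\Theta(X)h|\le C(\det\Gamma)^{-1/2}\|h\|_{L^2}$ for polynomials $h$ of fixed degree.
\item $\E\,\phi_\Theta(X)\le(1+Cn^{-1/2})(2\pi)^{-k}(\det\Gamma'')^{-1/2}$.
\item Suppose $\varrho\ge\E\,\phi_\Theta(X)$ and $\varrho\ge c(\det\Gamma)^{-1/2}$. For any indices $j_1,\dots,j_q$ with $q\le r_0$,
\[\E\prod_{i\le m}\phi_\Theta(X_i)\prod_{l\le q}\bar J(z_{j_l})\le e^{C\sqrt n}\varrho^m(d^{n/2}m!)^q.\]
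\end{enumerate}
\end{lem}

\begin{proof}
By Fourier inversion,
\begin{equation}\label{inv}
\E\,\phi_\Theta(X)h=(2\pi)^{-r}\int_{\R^r}e^{-t^\top\Theta t/2}\,\E\big[e^{i\ip{p,T_\bz(t)}}h\big]\,dt.
\end{equation}
Lemmas \ref{weight} and \ref{fourier} give (1). They also show that, for $h=1$, the range $|T_\bz(t)|\ge cn^{1/4}$ contributes at most $Ce^{-c\sqrt n}(\det\Gamma)^{-1/2}$. In the remaining range, \eqref{split} bounds the integrand by
\[\exp\big(-\tfrac12|T''|^2+Cn^{-1/2}|T''|^4\big)\le e^{-|T''|^2/2}+Cn^{-1/2}|T''|^4e^{-|T''|^2/4}.\]
Integration gives (2).

For (3), write $\det(\Id+BB^\top)=\sum_{I}\det(B_IB_I^\top)$, where $B_I$ consists of the rows in $I$. Fix sets $I_1,\dots,I_q$, and write each Gram determinant as a product of squared distances from a row to the span of the earlier rows. We may assume that the earlier factors are nonzero. Then row $i$ contributes
\[\phi_\Theta(X_i)\prod_{l:\,i\in I_l}|\pi_lB_i(z_{j_l})|^2,\]
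where $\pi_l$ depends on the earlier rows and has rank $s_l=m-|I_l\cap[1,i)|\ge m-i+1$. By \eqref{HW} and (1), the conditional expectation is at most $\varrho\,(1+C/\sqrt{m-i+1})\prod s_l$. Multiplying over $i$ gives $e^{C\sqrt n}\varrho^m\prod_lm!/(m-|I_l|)!$. Finally, $\sum_j\binom mj/j!\le e^{2\sqrt m}$.
\end{proof}

\begin{thm}\label{count}
Let $\Omega\subset\cM^k$ be measurable, let $\Omega^+$ be its $\lambda$-neighborhood, and let $\lambda^C\le\tau\le1$. The number of $k$-tuples of folds in $\Omega$ with $\Gamma\succeq\tau^2\Id$, multiplied by $\mathbf 1_\cE$, has expectation at most
\[e^{C\sqrt n\log n}\,\tau^{-C}\eps^k\big(\mu(\Omega^+)+e^{-cn^{0.6}}\big).\]
Moreover, the probability that $\cE$ holds and some $z$ has $|G(z)|\le R$ and $\sigma(z)\le\lambda$ is at most $e^{C\sqrt n\log n}\lambda\eps$.
\end{thm}

\begin{proof}
Apply Lemma \ref{volume}, and put $H:=n^{1/4}/\eta$. The sets $U$ of distinct tuples of folds are disjoint. For almost every $\bw\in U$, both $E(\bw)$ and $W:=T_\bw(\R^r)$ have dimension $r$, and $\|P|_W\|\le C\sqrt n\,\eta\le n^{5/6}/H$. So $E(\bw)$ is $H$-regular on $\cS$.

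Let $\Omega'$ be the deterministic set of $\bw\in\Omega^+$ with $\Gamma\succeq\frac12\tau^2\Id$ and $E(\bw)$ $H$-regular. On $\cE$ the number of tuples is at most $C\eta^k\int_{\Omega'}F$. By Lemma \ref{rough} and \eqref{volM}, the expectation of this is at most
\[e^{C\sqrt n}(\Lambda\eta)^k\int_{\Omega'}(\det\Gamma'')^{-m/2}\,d\mu,\qquad\text{where }\Lambda\eta=n^2\eps/\tau.\]

There are $e^{C\sqrt n\log n}$ possibilities for $I=I(E(\bw))$. Fix one. Let $a_j\ge a_j'$ be the numbers in Lemma \ref{gram} for $w_j$ and $V_j:=\R^I+\sum_{l<j}\Pi(w_l)$. The matrix $\Gamma''$ is a Gram matrix modulo $(\R^I)^{(d)}$, and the tensors belonging to $w_1,\dots,w_{j-1}$ lie in $V_j^{(d)}$. Therefore
\[\det\Gamma''\ge\prod_j\det\Gamma_{V_j}.\]
If all $a_j\le n^{-0.4}$, Lemma \ref{gram} gives $(\det\Gamma'')^{-m/2}\le e^{Cn^{0.2}}$. This accounts for the term $\mu(\Omega^+)$.

Otherwise $\det\Gamma''\ge(1+n^{-0.4})\prod_j(1-a_j)(1-a_j')$. The last product is the Gram determinant of the $r$ vectors of $\bw$ modulo $\R^I$. It equals $\Delta_1\Delta_2$, where $\Delta_1$ is their ordinary Gram determinant and $\Delta_2$ is the Gram determinant modulo $\R^I$ of their Gram--Schmidt basis $Y$. On $\Omega'$ we have $\det\Gamma''\ge(c\tau)^{2r}$ and $\Delta_2\ge\gamma^{2r}$. Hence
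\[(\det\Gamma'')^{-m/2}\le C\tau^{-C}e^{-cn^{0.6}}\gamma^{-r|I|}\,\Delta_1^{-(n-r)/2}\Delta_2^{-(n-r-|I|)/2}.\]
Under $\mu$, the frame $Y$ is Haar distributed and independent of $\Delta_1$. Write each $\Delta$ as a product of squared distances and apply \eqref{beta} to one vector at a time. The last two factors then have expectations at most $n^C$ and $n^{C(1+|I|)}$. This proves the first claim.

For the second, take $k=1$, $\tau=1$, $\Omega=\cM$, and use the last assertion of Lemma \ref{volume} with Markov's inequality.
\end{proof}

\begin{dfn}
Put $\omega:=n^{-1/5}$. A tuple $\bz$ is {\em $a$-generic} if $\|x_j\|_4,\|v_j\|_4\le a\omega$ for all $j$, and every inner product between a vector of $z_j$ and a vector of $z_l$, $l\ne j$, is at most $a\omega$ in absolute value. {\em Generic} means $1$-generic. Let $\cQ$ be the event that any two generic folds in distinct orbits form a generic pair. \dia
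\end{dfn}

\noindent By concentration on the sphere, the tuples that are not $\frac12$-generic have measure at most $e^{-cn^{0.6}}$.

\begin{cor}\label{bad}
\begin{enumerate}
\item The probability that $\cE$ holds and $L(P)\le\delta$, but $L(P)$ is not attained at a generic fold, is $o(\eps)$.
\item $\Prob(\cE\setminus\cQ)\le\eps^2e^{-cn^{0.6}}$.
\item $\E[\mathsf N^k\mathbf 1_\cE]\le\lambda^{-C}$ for $2k\le r_0$.
\end{enumerate}
\end{cor}

\begin{proof}
A minimizer with $|G|\le\delta$ either has $\sigma<\lambda$ or is a fold. So (1) follows from Theorem \ref{count} with $k=1$ and $\tau=1$.

Put $\theta:=\lambda^{6d}$, and call a tuple {\em separated} if $\dist(x_j,\sum_{l<j}\Pi(z_l))\ge\theta$ for all $j$. By Lemma \ref{gram} such a tuple has $\det\Gamma\ge(c\theta^4)^{2k}$, and so $\Gamma\succeq\lambda^C\Id$.

We claim that on $\cE$ any two folds $(x,v)$, $(x',v')$ in distinct orbits are separated. Otherwise some unit vector $y\in\Pi(x,v)$ has $|y-x'|\le2\theta$. By Lemma \ref{folds}(2), $|\ip{y,v}|\ge\lambda^5/4$. Pairing with $v^d$ shows that $y^d$ is at distance at least $c\lambda^{5d}$ from the span of $x^d$ and $x^{d-1}v$. Also $|P(y^d)|\le R+Cn^2\theta$. So these three tensors span a three-dimensional space $W$ with $\|P|_W\|\le Cn^2\lambda^d$. Let $E$ be a three-dimensional space containing $x$, $v$, and $e_1$. Then $W\subset E^{(d)}$ but $E$ is not spread, which contradicts $\cS$. This proves the claim, and (2) follows from Theorem \ref{count} applied to the non-generic pairs.

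By Lemma \ref{folds}(2) and packing, at most $(C/\lambda^5)^{r_0}$ orbits have $x$ within $\theta$ of a given subspace of dimension at most $r_0$. So if $\mathsf N\ge2(C/\lambda^5)^{r_0}$, a greedy choice produces at least $(\mathsf N/2)^k$ separated $k$-tuples. Theorem \ref{count} with $\Omega=\cM^k$ gives (3).
\end{proof}

\subsection{Universality of the Jacobian}
Fix $u_1,\dots,u_k>0$, and let $\Theta:=\delta^2\mathrm{diag}(u_1^2,u_1^2,\dots,u_k^2,u_k^2)$. Then $\prod_i\phi_\Theta(X_i)=\prod_j\phi_{u_j}(G(z_j))$. Put $H:=n^{1/4}/\delta$, and let $\Omega_a$ be the set of $a$-generic tuples for which $E(\bz)$ is $H$-regular.

Fix $\bz\in\Omega_2$. Let $\E^*$ and $\Prob^*$ refer to the measure under which the equations are independent, each with its original law reweighted by $\phi_\Theta(X)/\E\phi_\Theta(X)$. Let $g^{(1)},\dots,g^{(k)}$ be standard Gaussian vectors in $\R^m$, independent of each other and of $P$, and form the $m\times n$ matrices
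\[Z^{(j)}:=[A(z_j)\,|\,b(z_j)\,|\,g^{(j)}].\]
Let $\beta_j\in\R^n$ be the row of $Z^{(j)}$ belonging to the equation $p$. It is the image of the coefficients of $p$ and the extra Gaussians under a matrix $U_j$ with $U_jU_j^\top=\Id$. Write $\vartheta_\alpha:=T_\bz(t)_\alpha$. Since $d\ge2$, genericity gives
\begin{equation}\label{small}
\sum_\alpha\vartheta_\alpha^4\le Cn^{-8/5}|t|^4,\qquad\sum_\alpha|\vartheta_\alpha|^3\le Cn^{-4/5}|t|^3,\qquad|U_je_\alpha|\le C\omega.
\end{equation}

The covariances under the original measure are inner products of tensors. For instance,
\[d\,\ip{x^{d-1}w,\,y^{d-1}w'}=\ip{x,y}^{d-1}\ip{w,w'}+(d-1)\ip{x,y}^{d-2}\ip{x,w'}\ip{y,w}.\]
In this way we find, in operator norm and for $j\ne l$,
\begin{equation}\label{cov}
\begin{gathered}
\Gamma=\Id+O(\omega^2),\qquad\mathrm{Cov}(\beta_j,X)=O(\omega),\\
\mathrm{Cov}(\beta_j,\beta_l)=O(1)\,f_{jl}f_{lj}^\top+O(\omega).
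\end{gathered}
\end{equation}
Here $O(1)$ is a scalar, and $f_{jl}\in\R^n$ is the coordinate vector of the projection of $x_l$ onto $\Pi(z_j)^\perp$, padded with two zeros.

\begin{lem}\label{row}
Let $\pi,\pi'$ be orthogonal projections in $\R^n$ of ranks $s,s'\ge1$ with $|s-s'|\le2$. For $j\ne l$ put $q:=|\pi\beta_j|^2/s-1$ and $q':=|\pi'\beta_l|^2/s'-1$.
\begin{enumerate}
\item $\E\phi_\Theta(X)=(1+O(n^{-3/2}))(2\pi)^{-k}(\det\Gamma)^{-1/2}$.
\item $\E^*|q|^a\le Cs^{-a/2}$ for fixed $a$, and $|\E^*q|\le C\omega^2/s$.
\item $|\E^*qq'|\le C(n^{-1/6}/s+1/s^2)$.
\item Let $h$ be a product of a fixed number of forms $\ip{y,\beta_j}$, with varying $j$ and $|y|\le1$. Then $\E^*h$ is within $o(1)$ of the unweighted expectation of $h$ for Gaussian coefficients.
\item $\E^*\cos(\tau_0\ip{p,T})=\E\cos(\tau_0\ip{p,T})+o(1)$ for $T\in\cT$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemmas \ref{weight} and \ref{fourier}, in \eqref{inv} we may restrict to $|t|\le\log n$ and drop the factor $e^{-t^\top\Theta t/2}$, with an error $O(n^{-10}\|h\|_{L^2})$. Put $\kappa_3:=\E\xi^3$. In this range \eqref{small} gives
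\[\Phi(t):=\prod_\alpha\varphi(\vartheta_\alpha)=e^{-t^\top\Gamma t/2}\Big(1-\frac{i\kappa_3}6\sum_\alpha\vartheta_\alpha^3+O\big(n^{-8/5}(1+|t|)^6\big)\Big).\]
The cubic term is odd in $t$ and integrates to zero. This proves (1).

The first part of (2) follows from Lemma \ref{rough}(1) and \eqref{HW}. Under the complex weight $e^{i\vartheta_\alpha c_\alpha}/\varphi(\vartheta_\alpha)$, the variable $c_\alpha$ has mean $\mathsf m_\alpha=i\vartheta_\alpha+O(\vartheta_\alpha^2)$ and variance $1+i\kappa_3\vartheta_\alpha+O(\vartheta_\alpha^2)$. Therefore
\[s\,\E e^{i\ip{t,X}}q=\Phi(t)\Big(i\kappa_3\sum_\alpha|\pi U_je_\alpha|^2\vartheta_\alpha+O\big(|U_j\mathsf m|^2+\omega^2|t|^2\big)\Big).\]
By \eqref{small} and \eqref{cov}, $|U_j\mathsf m|\le C\omega(1+|t|)^2$. The sum is linear in $t$, and is $O(\omega\sqrt s\,|t|)$ by Cauchy--Schwarz. Its integral against $e^{-t^\top\Gamma t/2}$ vanishes, so its integral against $\Phi$ is $O(\omega\sqrt s\,n^{-4/5})=O(\omega^2)$. This proves (2).

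For (3) we follow Lindeberg and replace the $c_\alpha$ by Gaussians one at a time in $f:=e^{i\ip{t,X}}qq'$. The total change in $\E f$ is at most $C\sum_\alpha\sup\|\partial_\alpha^3f\|_{L^2}$. The supremum is over the intermediate random vectors, with coordinate $\alpha$ multiplied by a number in $[0,1]$. Put $\nu_\alpha:=|\pi U_je_\alpha|+|\pi'U_le_\alpha|$, so that $\nu_\alpha\le C\omega$ and $\sum\nu_\alpha^2\le Cs$. In $L^4$, the quantities $q$, $\partial_\alpha q$, $\partial_\alpha^2q$ are $O(s^{-1/2})$, $O(\nu_\alpha/s)$, $O(\nu_\alpha^2/s)$ respectively, and likewise for $q'$. The total change is thus at most
\[C\sum_\alpha\Big(\frac{|\vartheta_\alpha|^3}s+\frac{\vartheta_\alpha^2\nu_\alpha+|\vartheta_\alpha|\nu_\alpha^2}{s^{3/2}}+\frac{\nu_\alpha^3}{s^2}\Big)\le\frac{C\omega(1+|t|)^3}s.\]
Its integral over $|t|\le\log n$ is $O(n^{-1/6}/s)$.

For Gaussian coefficients, the integral over all $t$ is the density of $X$ at $0$ times $\E[qq'\,|\,X=0]$, and the range $|t|>\log n$ is negligible. By \eqref{cov}, conditioning on $X=0$ changes the covariance of $(\beta_j,\beta_l)$ by a matrix of bounded rank and norm $O(\omega^2)$. Also $\pi\,\mathrm{Cov}(\beta_j,\beta_l)\,\pi'$ has squared Frobenius norm $O(\omega^2s+1)$. Wick's formula gives $\E[qq'\,|\,X=0]=O(\omega^2/s+1/s^2)$, and (3) follows.

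The same replacement proves (4). Now let $\nu_\alpha$ be the sum of the numbers $|\ip{y,U_je_\alpha}|$ over the factors of $h$. Then $\nu_\alpha\le C\omega$, $\sum\nu_\alpha^2\le C$, and $\|\partial_\alpha^3(e^{i\ip{t,X}}h)\|_{L^2}\le C(|\vartheta_\alpha|+\nu_\alpha)^3$. The total error is $O(\omega\log^Cn)$.

For (5), use \eqref{inv} with $h=e^{i\tau_0\ip{p,T}}$. The inequality $\Psi(T_1+T_2)\ge\frac12\Psi(T_1)-|T_2|^2$ again lets us restrict to $|t|\le\log n$. The tensor $T$ involves only the variables in a set $I$ with $|I|\le r_0\sqrt n$. The part of $T_\bz(t)$ in $(\R^I)^{(d)}$ has norm $O(n^{-0.15}|t|)$, because $|\pi_{\R^I}y|^2\le|I|^{1/2}\|y\|_4^2$. After removing that part, the two linear forms in $p$ are independent. So
\[\E e^{i\ip{t,X}}h=\Phi(t)\,\E h+O(n^{-0.15}|t|),\]
and integration gives (5).
\end{proof}

\begin{thm}\label{universal}
Uniformly in $\bz\in\Omega_2$,
\[\E^*\prod_{j\le k}J(z_j)=(1+o(1))\Big(\sqrt{2/\pi}\,\sqrt{d-1}\;d^{(n-2)/2}\,m!\Big)^k.\]
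\end{thm}

\begin{proof}
For a standard Gaussian vector $g$ we have $\E_g|\det[A\,|\,g]|=\sqrt{2/\pi}\sqrt{\det A^\top A}$. So it suffices to show that
\begin{equation}\label{goal}
\E^*\prod_j\big|\det[A(z_j)\,|\,b(z_j)]\big|\,\big|\det[A(z_j)\,|\,g^{(j)}]\big|=(1+o(1))\big(\tfrac2\pi\,m!\big)^k.
\end{equation}
Let $S$ be a large integer and $\ell:=m-S$. We let $n\to\infty$ first and then $S\to\infty$. The constants in the $O(\cdot)$ terms below do not depend on $S$. For a subspace $V\subset\R^n$, let $\mathrm v_j(V)$ be the $\ell$-dimensional volume spanned by the projections onto $V$ of the first $\ell$ rows of $Z^{(j)}$. Write $(a)_\ell:=a(a-1)\cdots(a-\ell+1)$.

{\em Step 1: the first $\ell$ rows.} We claim that, for deterministic subspaces $V_j,V_j'$ of codimension at most $2$,
\begin{equation}\label{seq}
\E^*\prod_j\mathrm v_j(V_j)\,\mathrm v_j(V_j')=\big(1+O(S^{-1/2})+o(1)\big)\prod_j\sqrt{(\dim V_j)_\ell\,(\dim V_j')_\ell}.
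\end{equation}
Reveal the rows in order, assuming that the product so far is nonzero. Row $i$ multiplies it by $\prod_j|\pi_j\beta_j||\pi_j'\beta_j|$. Here $\pi_j$ projects onto the intersection of $V_j$ with the kernel of the earlier rows of $Z^{(j)}$, and has rank $s_j=\dim V_j-i+1$. The projection $\pi_j'$ and its rank $s_j'$ are defined in the same way. All these ranks are within $1$ of $s:=m-i+1$.

Define $q_j,q_j'$ by $|\pi_j\beta_j|^2=s_j(1+q_j)$ and $|\pi_j'\beta_j|^2=s_j'(1+q_j')$. We have $\sqrt{1+q}=1+q/2-q^2/8+O(|q|^3)$ for all $q\ge-1$. So $\prod_j\sqrt{(1+q_j)(1+q_j')}$ equals
\[1+\frac12\sum_j(q_j+q_j')-\frac18\sum_j(q_j-q_j')^2+\frac14\sum_{j<l}(q_j+q_j')(q_l+q_l'),\]
up to terms of order three and higher, whose expectation is $O(s^{-3/2})$ by Lemma \ref{row}(2). The ranges of $\pi_j$ and $\pi_j'$ have codimension at most $2$ in the same kernel. Hence $\E^*(q_j-q_j')^2=O(s^{-2})$ by Lemma \ref{rough}(1). With Lemma \ref{row}(2) and (3), the conditional expectation of the factor from row $i$ is
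\[\big(1+O(s^{-3/2}+n^{-1/6}/s)\big)\prod_j\sqrt{s_js_j'}.\]
Multiplying over $S<s\le m$ proves \eqref{seq}.

{\em Step 2: the kernels.} Let $V_b$ and $V_g$ be the coordinate hyperplanes of $\R^n$ that correspond to the columns of $[A\,|\,b]$ and $[A\,|\,g]$. Let $\hat\E$ be expectation over the first $\ell$ rows, with $\Prob^*$ further reweighted by $\prod_j\mathrm v_j(V_b)\mathrm v_j(V_g)$. By \eqref{seq}, the normalizing constant is $(1+O(S^{-1/2})+o(1))(m!/S!)^k$.

Where the weight is nonzero, the kernel $\cK_j$ of the first $\ell$ rows of $Z^{(j)}$ has dimension $S+1$. It contains the hyperplanes $\cK_j^b:=\cK_j\cap V_b$ and $\cK_j^g:=\cK_j\cap V_g$. Let $\chi_j$ be the angle between them. For a unit vector $f\in V_b$, the identity $\det(\Id-MM^\top)=\det(\Id-M^\top M)$ gives
\begin{align*}
\mathrm v_j(V_b\cap f^\perp)&=|\pi_{\cK_j^b}f|\;\mathrm v_j(V_b),\\
\mathrm v_j(V_b\cap V_g)\,\mathrm v_j(\R^n)&=\sin\chi_j\;\mathrm v_j(V_b)\,\mathrm v_j(V_g).
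\end{align*}
The first formula also holds with $g$ in place of $b$. We now apply \eqref{seq} with these subspaces at the index $j$. Since $(m-1)_\ell/(m)_\ell=S/m$ and $(m+1)_\ell/(m)_\ell=(m+1)/(S+1)$, we obtain
\begin{equation}\label{kernels}
\begin{gathered}
\hat\E\big(|\pi_{\cK_j^b}f_{jl}|+|\pi_{\cK_j^g}f_{jl}|\big)=O(\sqrt{S/m}),\\
\hat\E\cos^2\chi_j\le2\,\hat\E(1-\sin\chi_j)=O(S^{-1/2})+o(1).
\end{gathered}
\end{equation}

{\em Step 3: the last $S$ rows.} Condition on the first $\ell$ rows. The product in \eqref{goal} is the weight from Step 2 times $2k$ absolute $S\times S$ determinants. These are the determinants of the last $S$ rows of $Z^{(j)}$ restricted to $\cK_j^b$ and to $\cK_j^g$. Their product is a continuous function, of polynomial growth, of a fixed number of linear forms in the last rows. By Lemma \ref{row}(4) and the method of moments, its conditional expectation is uniformly within $o(1)$ of the value for unweighted Gaussian coefficients.

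That value is a bounded continuous function of the covariances of the linear forms. By \eqref{cov} and \eqref{kernels}, the covariances between different indices $j$ tend to $0$ in probability under $\hat\E$. When they vanish, the value is a product over $j$. In suitable bases, the two matrices with index $j$ share an $S\times(S-1)$ standard Gaussian block $M$. Their last columns are independent of $M$ and have correlation $\pm\cos\chi_j$. So the $j$th factor is
\[\E\det(M^\top M)\cdot\E|\gamma_1\gamma_2|=S!\cdot\tfrac2\pi\big(1+O(\cos^2\chi_j)\big),\]
where $\gamma_1,\gamma_2$ are standard Gaussians with correlation $\cos\chi_j$. By \eqref{kernels}, the left side of \eqref{goal} is $(1+O(S^{-1/2})+o(1))(\frac2\pi m!)^k$. Now let $S\to\infty$.
\end{proof}

\begin{cor}\label{mean}
For $a\in\{\frac12,2\}$, let $Y_a:=\int_{\Omega_a}\prod_j\phi_{u_j}(G(z_j))J(z_j)\,d\bz$. Then
\[\E Y_a=(1+o(1))(2\Lambda)^k.\]
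\end{cor}

\begin{proof}
By Lemma \ref{row}(1), Theorem \ref{universal}, and \eqref{volM},
\[\E Y_a=(1+o(1))(2\Lambda)^k\int_{\Omega_a}(\det\Gamma)^{-m/2}\,d\mu.\]
A $2$-generic tuple spans a spread subspace, since each unit vector $y$ in it has $|\pi_{\R^I}y|^2\le Cn^{3/8}\omega^2=o(1)$ for $|I|\le n^{3/4}$. With Lemma \ref{lattice} this gives $\mu(\Omega_a)\to1$.

Let $\iota$ be the largest absolute inner product between vectors of different pairs. The diagonal blocks of $\Gamma$ are identities and its other entries are $O(\iota^2)$. Hence $1\le(\det\Gamma)^{-m/2}\le e^{Cn\iota^4}$. This is $1+o(1)$ when $\iota\le n^{-1/3}$. The rest of $\Omega_a$ has measure at most $e^{-cn^{1/3}}$, and there the integrand is at most $e^{Cn^{1/5}}$. So the integral tends to $1$.
\end{proof}

\subsection{The Limit Theorem and its Consequences}
Let $\cG:=\cE\cap\cQ$. When $\|P\|_\op\le n^2$, list the values of $|G|/\delta$ on the orbits of generic folds as $s_1,s_2,\dots$. Let $\psi_u(s):=\sqrt{2/\pi}\,u^{-1}e^{-s^2/2u^2}$, which is a probability density on $[0,\infty)$, and put
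\[\Xi_k:=\sum_{i_1,\dots,i_k\text{ distinct}}\ \prod_{j\le k}\psi_{u_j}(s_{i_j}).\]

\begin{lem}\label{moments}
For $4k\le r_0$ and fixed $u_1,\dots,u_k>0$,
\[\eps^k-o(\eps)\le\E[\Xi_k\mathbf 1_\cG]\le(1+o(1))\eps^k.\]
\end{lem}

\begin{proof}
By Lemma \ref{folds}(3), the four neighborhoods of an orbit with value $s$ contribute $(1+o(1))\frac2\delta\psi_u(s)$ to $\int\phi_u(G)J$. On $\cG$, generic folds from distinct orbits form generic tuples. The points $\bw$ in the corresponding products of neighborhoods are $2$-generic, and $W:=T_\bw(\R^r)$ satisfies $\|P|_W\|\le CR\le n^{5/6}/H$. By the definition of $\cS$, these points lie in $\Omega_2$. Thus $\Xi_k\mathbf 1_\cG\le(1+o(1))(\delta/2)^kY_2$, and Corollary \ref{mean} gives the upper bound.

For the lower bound, let $Y^-$ be obtained from $Y_{1/2}$ by imposing the conditions $\|P\|_\op\le n^2$, $|G(z_j)|\le R$, and $\sigma(z_j)\ge2\lambda$ for all $j$. We check that each condition costs $o(\Lambda^k)$ in expectation.
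\begin{itemize}
\item The first fails with probability at most $e^{-cn^4}$, while $\|Y_{1/2}\|_{L^2}\le e^{Cn^2}$ by Hadamard's inequality.
\item If $|G(z_j)|>R$, then $\phi_{u_j}(G(z_j))\le4^me^{-cn^{1.1}}\phi_{2u_j}(G(z_j))$. Apply Corollary \ref{mean} with $2u_j$ in place of $u_j$.
\item If the first two hold and some $\sigma(z_j)<2\lambda$, then $\prod J\le Cn^4\lambda\prod\bar J$ by Lemma \ref{jac}. By Lemma \ref{rough}(3) with $\varrho=\E\phi_\Theta(X)$, the loss is at most $\lambda e^{C\sqrt n}\,\E Y_{1/2}$.
\end{itemize}
So $(\delta/2)^k\E Y^-=(1+o(1))\eps^k$. By Lemma \ref{folds}(1), every tuple that contributes to $Y^-$ is close to a tuple of generic folds in distinct orbits. Lemma \ref{folds}(3) then gives
\[(\delta/2)^kY^-\le(1+o(1))\Xi_k\le C\mathsf N^k.\]

It remains to show that $(\delta/2)^k\E[Y^-\mathbf 1_{\cG^c}]=o(\eps)$. If $Y^-\ne0$ and $\cG$ fails, then one of $\cS_0^c$, $\cS_0\setminus\cS$, $\cE\setminus\cQ$ occurs.

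For each $\bz\in\Omega_{1/2}$, Lemma \ref{row}(5) and Hoeffding's inequality give $\Prob^*(\cS_0^c)\le e^{-cn}$. By Cauchy--Schwarz and Lemma \ref{rough}(3),
\[\E^*\Big[\mathbf 1_{\cS_0^c}\prod_jJ(z_j)\Big]\le e^{-cn}(d^{n/2}m!)^k.\]
So $\cS_0^c$ contributes $O(e^{-cn}\eps^k)$. By Lemma \ref{folds}(2) and Theorem \ref{structure}, $\cS_0\setminus\cS$ contributes at most $Ce^{C_dkn-K_0n}\le Ce^{-2n}=o(\eps)$. By Corollary \ref{bad}, $\cE\setminus\cQ$ contributes at most
\[C\big(\E[\mathsf N^{2k}\mathbf 1_\cE]\,\Prob(\cE\setminus\cQ)\big)^{1/2}\le\lambda^{-C}e^{-cn^{0.6}}\eps=o(\eps).\qedhere\]
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}:}
We take $c:=c_*/2$. By passing to subsequences, it is enough to prove the estimate along any sequence $\eps=\eps_n$ that has a limit in $[0,\infty]$.

Suppose first that $e^{-n}\le\eps_n\le\eps_0$. Let $\mathsf N_1$ be the number of indices with $s_i\le1$ if $\cG$ holds, and $0$ otherwise. If $\mathsf N_1\ge1$, then $L(P)\le\delta$. By Corollary \ref{bad} and the bound on $\Prob(\cE^c)$,
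\begin{equation}\label{reduce}
\Prob(L(P)\le\delta)=\Prob(\mathsf N_1\ge1)+o(\eps)+O(e^{-c_*n}).
\end{equation}

Let $\nu_k$ be $\eps^{-k}$ times the mean measure of the tuples $(s_{i_1},\dots,s_{i_k})$ with distinct indices, counted on $\cG$. Suppose that $k=1$, or that $\eps_n$ has a positive limit and $4k\le r_0$. Lemma \ref{moments} then says that $\int\prod_j\psi_{u_j}\,d\nu_k\to1$ for all $u_1,\dots,u_k>0$. Lebesgue measure on $[0,\infty)^k$ gives the value $1$ to the same integrals. Multiply both measures by $e^{-|s|^2}$ and use the coordinates $e^{-s_j^2}\in[0,1]$. All moments of the resulting finite measures converge, so the measures converge weakly. In particular $\nu_k([0,1]^k)\to1$, that is,
\[\E\big[\mathsf N_1(\mathsf N_1-1)\cdots(\mathsf N_1-k+1)\big]=(1+o(1))\eps^k.\]

If $\eps_n\to0$, we use this for $k=1$. The upper bound in Lemma \ref{moments} gives $\E[\mathsf N_1(\mathsf N_1-1)]=O(\eps^2)$. So $\Prob(\mathsf N_1\ge1)=(1+o(1))\eps$, and \eqref{reduce} gives the theorem.

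If $\eps_n\to\eps_\infty\in(0,\infty)$, we use \eqref{reduce} and the Bonferroni inequalities. Up to $o(1)$, they place $\Prob(L(P)\le\delta)$ between any two consecutive partial sums of $\sum_{k\ge1}(-1)^{k+1}\eps_\infty^k/k!$ having at most $r_0/4$ terms. Since $r_0$ is arbitrary, the probability tends to $1-e^{-\eps_\infty}$.

The remaining cases, $\eps_n<e^{-n}$ and $\eps_n\to\infty$, follow by monotonicity in $\eps$. \hfill$\blacksquare$

\medskip
\noindent{\bf Proof of Corollary \ref{maincor}:}
The quantity $\|P\|_W^2$ is a sum of $N\ge n^3/4$ independent sub-exponential variables of mean $1$. By Bernstein's inequality, $\|P\|_W/\sqrt N$ is within $n^{-1/2}$ of $1$, except with probability $O(e^{-cn^2})$. Apply Theorem \ref{main} with $\eps=(1\pm n^{-1/2})/t$. \hfill$\blacksquare$

\subsection{On the Optimality of the Estimates}
The additive term in Theorem \ref{main} has the right form. Let $\xi$ be a random sign and $n\ge4$. With probability at least $2^{-(d+1)m}$, all the $p_i$ restrict on the $(x_1,x_2)$-plane to one and the same binary form, in which $x_1^d$ and $x_2^d$ have opposite signs. They then share a real root $x$ in that plane. Independently, with probability $2^{-dm}$, the coefficients of $x_1^ax_2^{d-1-a}x_3$ and $x_1^ax_2^{d-1-a}x_4$ agree in every $p_i$ for every $a$. In that case $DP(x)(e_3-e_4)=0$. Hence $\Prob(L(P)=0)\ge2^{-(2d+1)m}$. We have not tried to find the best exponent $c$.

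Our theorem concerns square systems with one fixed degree and i.i.d.\ coefficients. The estimates of \cite{EPR1} also cover mixed degrees, over-determined systems, and dependent coefficients, and we prove no limit law in those settings.

\end{document}
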